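\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title{The Dirichlet energy of the maximal function in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the centered Hardy-Littlewood maximal operator over Euclidean balls does not increase the Dirichlet energy when the dimension is sufficiently large. In these dimensions the best constant in Kinnunen's gradient inequality for $p=2$ is therefore $1$, and we determine all cases of equality.
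\end{abstract}

\maketitle

\section{Introduction}

\subsection{Historical overview}
Write $A_rf(x)$ for the mean of $f\in L^1_{loc}(\R^d)$ over the Euclidean ball $B_r(x)$. The centered Hardy-Littlewood maximal function of $f$ is
\[
Mf(x)=\sup_{r>0}A_r|f|(x).
\]
Kinnunen \cite{Ki} proved that $|\nabla Mf|\le M|\nabla f|$ for $f\in W^{1,p}(\R^d)$ and $p>1$. Hence
\begin{equation}\label{Kin}
\|\nabla Mf\|_{L^p(\R^d)}\le C\,\|\nabla f\|_{L^p(\R^d)},
\end{equation}
where $C$ is the norm of $M$ on $L^p(\R^d)$. By a theorem of Stein \cite{St,SS}, this norm is bounded independently of $d$. It exceeds $1$ for every finite $p$, and on the line it equals $p/(p-1)$, as Madrid \cite{Ma} has recently shown. At the endpoint $p=1$, inequality \eqref{Kin} is due to Kurka \cite{Ku} for $d=1$; for higher dimensions see the recent preprints \cite{OA,Lo}.

The best constant in \eqref{Kin} is much less understood. For the \emph{uncentered} operator on the line it was found by Aldaz and P\'erez L\'azaro \cite{AP} for $p=1$, by Aldaz, Colzani and P\'erez L\'azaro \cite{ACP} for $p=\infty$, and by Liao, Madrid and Palsson \cite{LMP} for $1<p<\infty$. The last paper mentions the centered operator and higher dimensions among the further settings for this problem. To our knowledge, the best constant for $M$ was not known for any finite $p$ in any dimension.

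The closest earlier result is that of Carneiro and Svaiter \cite{CS}. They showed that the maximal operators of the Gauss and Poisson kernels satisfy \eqref{Kin} with $p=2$ and $C=1$ in every dimension. As observed in \cite{LMPW}, this was until recently the only source of sharp gradient bounds with $1<p<\infty$. It leads to the following question.

\smallskip
\noindent{\bf Question A.} What is the best constant in \eqref{Kin} for $p=2$? In particular, is $\|\nabla Mf\|_{L^2(\R^d)}\le\|\nabla f\|_{L^2(\R^d)}$?
\smallskip

The proof in \cite{CS} rests on the subharmonicity of the maximal function on the set where it exceeds $|f|$. That property comes from the semigroup structure of the two kernels. Averages over balls have no such structure: on the line, $Mf$ can have strict local maxima in this set \cite[Example 1.6]{BW}.

\subsection{Main result}
We answer Question A in all sufficiently large dimensions. For $d\ge3$, let $\dot H^1(\R^d)$ be the space of real-valued $f\in L^{2d/(d-2)}(\R^d)$ with $\nabla f\in L^2(\R^d)$. It contains $W^{1,2}(\R^d)$.

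\begin{theorem}\label{Thm1}
There is an absolute constant $d_0$ such that, for every $d\ge d_0$ and every $f\in\dot H^1(\R^d)$,
\begin{equation}\label{main}
\int_{\R^d}|\nabla Mf|^2\dd x+2d\int_{\R^d}\sup_{r>0}\frac{\big(A_r|f|-|f|\big)_+^2}{r^2}\dd x\le\int_{\R^d}|\nabla f|^2\dd x.
\end{equation}
In particular $\|\nabla Mf\|_{L^2(\R^d)}\le\|\nabla f\|_{L^2(\R^d)}$, with equality if and only if $|f|$ is superharmonic.
\end{theorem}

The function $\min\{1,|x|^{2-d}\}$ is superharmonic and lies in $W^{1,2}(\R^d)$ for $d\ge5$, so the constant $1$ is attained. We have not computed $d_0$, and the value given by the proof would be very large. Question A remains open for $d<d_0$.

The idea is to let the largest admissible radius grow from $0$ to $\infty$. The energy can increase only when the average at some point overtakes its previous record, and a dissipation term works against these events. We must show that they are rare. The difficulty is that the dissipation controls only \emph{positive parts} of averages of $\Delta f$, while the negative part of $\Delta f$ may be arbitrarily large and rough. We overcome it by showing that, in high dimensions, the $L^2$-norms of such positive parts are almost monotone in the radius (Proposition \ref{Prop_spheres}).

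In Section \ref{Sec2} we deduce Theorem \ref{Thm1} from estimates for positive parts, and in Section \ref{Sec3} we reduce these to a statement about spheres. Section \ref{Sec4} compares the harmonic measure of a ball with the heat kernel, uniformly in the position of the center. Section \ref{Sec5} completes the proof by a chaining argument.

\section{Proof of Theorem \ref{Thm1}}\label{Sec2}

\subsection{Preliminaries}
We write $\|\cdot\|$ for the norm of $L^2(\R^d)$ and
\[
\nn{F}^2=\int_0^\infty\|F(\cdot,r)\|^2\,\frac{\mathrm{d}r}{r}.
\]
Convolution with a kernel is denoted by juxtaposition. We use the following radial probability measures:
\begin{itemize}
\item $\sigma_r$ and $A_r$, the uniform distributions on $\partial B_r$ and $B_r$;
\item $\psi_r$, with density proportional to $(r^2-|x|^2)_+$, and $G_r=2r^{-2}\int_0^rs\,\psi_s\dd s$;
\item $\kappa_{h,r}$, for $h>0$, with density proportional to $(r^2-|x|^2)_+-(e^{-2h}r^2-|x|^2)_+$;
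\item $P_\tau$, with density $(4\pi\tau)^{-d/2}e^{-|x|^2/4\tau}$.
\end{itemize}
Every probability measure $\nu$ satisfies
\begin{equation}\label{Jensen}
\|(\nu F)_+\|\le\|F_+\|.
\end{equation}
Constants are absolute unless stated otherwise.

It suffices to prove \eqref{main} for $0\le f\in C_c^\infty(\R^d)$. Indeed, for $f\in\dot H^1$ choose such functions $f_j$ with $f_j\to|f|$ in $\dot H^1$ and almost everywhere. Then $Mf_j\to Mf$ in $L^{2d/(d-2)}$ and $A_rf_j\to A_r|f|$ pointwise. The inequality passes to the limit by weak lower semicontinuity and Fatou's lemma.

The statement on equality follows from \eqref{main}. If the energies agree, then $A_r|f|\le|f|$ a.e. for every $r$, so $\Delta|f|\le0$. Conversely, if $|f|$ is superharmonic, then $Mf=|f|$ a.e.

Fix $0\le f\in C_c^\infty(\R^d)$ and put
\[
\mu=\Delta f,\qquad u(x,r)=A_rf(x),\qquad\gamma(x,r)=\max_{0\le s\le r}u(x,s),
\]
where $u(\cdot,0)=f$. Subscripts on $u$ and $\gamma$ denote derivatives. The divergence theorem gives the classical identities
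\begin{equation}\label{ident}
u_r=\frac dr(\sigma_r-A_r)f=\frac{r}{d+2}\,\psi_r\mu,\qquad u-f=\frac{r^2}{2(d+2)}\,G_r\mu,\qquad\Delta u=u_{rr}+\frac{d+1}{r}\,u_r.
\end{equation}
Define
\[
Y=r\,\psi_r\mu=(d+2)u_r,\qquad g=r\,(G_r\mu)_+,\qquad K_h=r\,\kappa_{h,r}\,\mu.
\]
By \eqref{ident}, both $\|Y(\cdot,r)\|$ and $\|Y(\cdot,r)\|_\infty$ are $O(\min\{r,1/r\})$, with a constant depending on $f$ and $d$. In particular $\nn{\gamma_r}\le\nn{u_r}<\infty$. Since $(u-f)_+\le r\int_0^1\gamma_r(x,sr)\dd s$, Minkowski's inequality gives
\begin{equation}\label{Hardy}
\nn{g}\le2(d+2)\nn{\gamma_r}.
\end{equation}

\subsection{An energy inequality}
An \emph{excursion} at $x$ is a connected component of $\{r>0;\ Y(x,r)>0\}$. Let
\[
\mathcal B=\int_{\R^d}\sum_I\max_{r\in I}Y(x,r)^2\dd x,
\]
where $I$ runs over the excursions at $x$.

\begin{lemma}\label{Lem_energy}
We have $\|\nabla Mf\|^2\le\|\nabla f\|^2+(d+2)^{-2}\mathcal B-2(d+1)\nn{\gamma_r}^2$.
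\end{lemma}

\begin{proof}
Take a partition $0=r_0<\dots<r_N=R$, and set $u^k=u(\cdot,r_k)$ and $\gamma^k=\max_{i\le k}u^i$. These are Lipschitz functions of compact support. From $|a|^2-|b|^2\le2a\cdot(a-b)$ we get
\[
\|\nabla\gamma^{k+1}\|^2-\|\nabla\gamma^k\|^2\le2\int\nabla u^{k+1}\cdot\nabla(\gamma^{k+1}-\gamma^k)\dd x=-2\int\Delta u^{k+1}\,(\gamma^{k+1}-\gamma^k)\dd x.
\]
Sum over $k$ and let the mesh tend to zero. Then $\gamma^k-\gamma(\cdot,r_k)\to0$ uniformly. Since $\Delta u$ is Lipschitz in $r$, summation by parts and lower semicontinuity yield
\begin{equation}\label{runmax}
\|\nabla\gamma(\cdot,R)\|^2\le\|\nabla f\|^2-2\int_{\R^d}\int_0^R\gamma_r\,\Delta u\dd r\dd x.
\end{equation}

Fix $x$. For almost every $r$, we have $\gamma_r=u_r$ if $\gamma=u$ and $u_r>0$, and $\gamma_r=0$ otherwise. Within a component of $\{u_r>0\}\cap(0,R)$, the set $\{\gamma=u\}$ is either empty or an interval with endpoints $s\le s'$. By \eqref{ident}, such an interval contributes
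\[
-2\int_s^{s'}u_r\,\Delta u\dd r=u_r(x,s)^2-u_r(x,s')^2-2(d+1)\int_s^{s'}\gamma_r^2\,\frac{\mathrm{d}r}{r}.
\]
Insert this in \eqref{runmax} and let $R\to\infty$, using lower semicontinuity once more.
\end{proof}

\subsection{Estimates for positive parts}
The next proposition is the core of the argument. Its proof occupies Sections \ref{Sec3}--\ref{Sec5}.

\begin{proposition}\label{Prop_pos}
The following estimates hold for all sufficiently large $d$.
\begin{enumerate}
\item[(i)] If $0<h\le d^{-5}$, then $\nn{(K_h)_+}\le Cd\log(1/h)\,\nn g$.
\item[(ii)] If $h=d^{-5}$, then $\nn{(K_h)_+}\le C\nn g$.
\item[(iii)] If $h=d^{-5}$, $0<\theta<1$ and $d\ge d(\theta)$, then $\nn{(K_h)_+}\le(1+\theta)\nn{Y_+}+\theta\nn g$.
\end{enumerate}
\end{proposition}

\subsection{Conclusion of the proof}
We claim that, for large $d$,
\begin{equation}\label{claim}
\mathcal B\le\tfrac d4\,\nn g^2.
\end{equation}
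Together with \eqref{Hardy} and Lemma \ref{Lem_energy}, this gives $\|\nabla Mf\|^2+(d+2)\nn{\gamma_r}^2\le\|\nabla f\|^2$. Inequality \eqref{main} follows, because
\[
(u(x,R)-f(x))_+^2\le\frac{R^2}2\int_0^\infty\gamma_r^2\,\frac{\mathrm{d}r}r
\]
by the Cauchy-Schwarz inequality.

To prove \eqref{claim}, use the variable $t=\log r$ and omit $x$ from the notation. Put $n=d+1$ and
\[
D[a,b]=Y(b)-e^{-n(b-a)}Y(a).
\]
The definitions of $\psi_r$ and $\kappa_{h,r}$ show that, for every $h>0$,
\begin{equation}\label{DU}
D[t-h,t]=(1-e^{-nh})\,U_h(t),\qquad\text{where}\quad U_h=\frac{1-e^{-(n+1)h}}{1-e^{-nh}}\,K_h.
\end{equation}
The last fraction lies between $1$ and $1+1/n$. Now fix $h=d^{-5}$. Consider the grid $t_l=t_0+lh$, $l\in\Z$, with $t_0$ uniformly distributed in $[0,h)$, and write $y_l=Y(t_l)_+$.

\subsubsection*{Step 1: Discretization}
Let $\omega^2$ be the supremum of $\sum_iD[a_i,b_i]_+^2$ over finite families of non-overlapping intervals, each contained in a cell $[t_l,t_{l+1}]$. We show that
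\begin{equation}\label{discr}
\sum_I\max_IY^2\le2\omega^2+2\sum_l\big(y_{l+1}^2-y_l^2\big)_+.
\end{equation}
Let an excursion begin at $a\ge-\infty$ and attain its maximum at $s$. If $(a,s]$ contains no grid point, then $Y(s)=D[a,s]$. Otherwise, let $t_i$ and $t_k$ be the first and last grid points in $(a,s]$. Then $y_i=D[a,t_i]$ and $Y(s)\le y_k+D[t_k,s]_+$, so that
\[
Y(s)^2\le2D[a,t_i]^2+2\sum_{i\le l<k}\big(y_{l+1}^2-y_l^2\big)_++2D[t_k,s]_+^2.
\]
If $a=-\infty$, we take $i=-\infty$ and omit the first term. Summing over the excursions gives \eqref{discr}.

\subsubsection*{Step 2: Oscillation within the cells}
We use the dyadic argument of Rademacher and Menshov. Let $\mathcal D_k$ be the partition of the cells into intervals of length $h_k=2^{-k}h$. By continuity, it is enough to consider intervals $[a,b]$ with dyadic endpoints. Each of these splits into dyadic intervals $Q$, at most two of each length, and $D[a,b]\le\sum_Q(DQ)_+$. Minkowski's inequality then gives
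\[
\omega\le\sqrt2\,\sum_{k\ge0}\Big(\sum_{Q\in\mathcal D_k}(DQ)_+^2\Big)^{1/2}.
\]
By \eqref{DU} and Proposition \ref{Prop_pos} (i),
\begin{equation}\label{small}
\Big(\E\int\omega^2\dd x\Big)^{1/2}\le\sqrt2\sum_{k\ge0}n\,h_k^{1/2}\,\nn{(U_{h_k})_+}\le Cd^{-1/2}\log d\;\nn g.
\end{equation}

\subsubsection*{Step 3: Increments along the grid}
Let $\alpha=1-e^{-nh}\le1/2$ and $w_l=U_h(t_{l+1})_+$. By \eqref{DU} we have $y_{l+1}\le(1-\alpha)y_l+\alpha w_l$, and hence
\begin{equation}\label{convex}
y_{l+1}^2-y_l^2\le\alpha(w_l^2-y_l^2)-\alpha(1-\alpha)(w_l-y_l)^2.
\end{equation}
Write $\mathcal U=\nn{(U_h)_+}$ and $\mathcal Y=\nn{Y_+}$. Sum \eqref{convex} over $l$, integrate in $x$ and average over $t_0$. The left-hand side telescopes to zero, so
\[
h\,\E\int\sum_l(w_l-y_l)^2\dd x\le2(\mathcal U^2-\mathcal Y^2).
\]
In particular $\mathcal Y\le\mathcal U$. Parts (ii) and (iii) of Proposition \ref{Prop_pos} now give $\mathcal U^2-\mathcal Y^2\le C(\theta+1/d)\nn g^2$. Inequality \eqref{convex} also implies $(y_{l+1}^2-y_l^2)_+\le2\alpha w_l|w_l-y_l|$. Since $\alpha\le nh$, we obtain
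\begin{equation}\label{large}
\E\int\sum_l\big(y_{l+1}^2-y_l^2\big)_+\dd x\le2n\,\mathcal U\,\sqrt{2(\mathcal U^2-\mathcal Y^2)}\le Cd\sqrt{\theta+1/d}\;\nn g^2.
\end{equation}
Choose $\theta$ small and then $d$ large. Then \eqref{discr}, \eqref{small} and \eqref{large} yield \eqref{claim}. \qed

\section{Proof of Proposition \ref{Prop_pos} - Reduction to spheres}\label{Sec3}

\subsection{A positive decomposition}
We first write $\kappa=\kappa_{h,1}$ as a positive combination of translates of the kernels $G_\rho$. The tool is a variant of Muller's walk on spheres \cite{Mu}.

\begin{lemma}\label{Lem_walk}
Let $j_0\ge0$ be an integer and $b=2^{-j_0}$. There are nonnegative radial measures $p'$ and $p_j$, $j\ge j_0$, on $B_1$ such that
\[
\kappa=p'A_bG_b+\sum_{j\ge j_0}p_j\,G_{2^{-j}},\qquad p'G_b\le\kappa,\qquad p_j(B_1)\le\kappa\{|x|>1-3\cdot2^{-j}\}.
\]
If $j_0=0$, then $p'=0$.
\end{lemma}

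\begin{proof}
Direct computation gives $-\Delta\kappa=\nu-\nu(B_1)\sigma_1$, where $\nu$ is a finite positive radial measure on the open ball $B_1$. For $y\in B_1$, let $\rho(y)$ be the largest number $2^{-j}\le1-|y|$ with $j\ge j_0$. Consider the Markov chain with $Z_0$ distributed as $\nu/\nu(B_1)$ and $Z_{k+1}$ uniform in $B_{\rho(Z_k)}(Z_k)$. It is a bounded martingale, so $\rho(Z_k)\to0$ and $Z_k$ converges to a point of $\partial B_1$. By symmetry the limit has law $\sigma_1$.

Let $\lambda=\nu(B_1)\sum_k\mathrm{law}(Z_k)$ and $p=\frac{\rho^2}{2(d+2)}\lambda$. For smooth $w$, telescoping and \eqref{ident} give
\[
\int\Delta w\dd\kappa=\int\big(A_{\rho(y)}w-w\big)(y)\dd\lambda(y)=\int G_{\rho(y)}\Delta w(y)\dd p(y).
\]
Taking $w=|x|^2$ shows that $p$ is a probability measure. Taking general $w$ shows that $\kappa=\int G_{\rho(y)}(\cdot-y)\dd p(y)$. Consequently
\[
p\{2^{-j}\le1-|y|<2^{1-j}\}\le\kappa\{|x|>1-3\cdot2^{-j}\}\qquad(j\ge j_0).
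\]

For $j>j_0$, let $p_j$ be the restriction of $p$ to $\{\rho=2^{-j}\}$. Let $p'$ be the restriction of $p$ to $\{1-|y|\ge2b\}$. One step of the chain from the latter set has law $A_b$ and lands in $\{\rho=b\}$. Hence the measure $p_{j_0}=p|_{\{\rho=b\}}-p'A_b$ is nonnegative. Its mass is $p\{b\le1-|y|<2b\}$, and the lemma follows.
\end{proof}

\subsection{The estimate for spheres}
From now on, $b$ is the power of $2$ with $d^{-7}/2<b\le d^{-7}$. For $\mu\in C_c^\infty(\R^d)$, put $g_j=2^{-j}\|(G_{2^{-j}}\mu)_+\|$.

\begin{proposition}\label{Prop_spheres}
\leavevmode
\begin{enumerate}
\item[(i)] For large $d$ there are $w_j\ge0$, with $\sum_jw_j\le C$, such that
\[
\|(\sigma_RA_bG_b\,\mu)_+\|\le\sum_{j\ge0}w_jg_j\qquad\text{for all }\tfrac9{10}\le R\le1.
\]
\item[(ii)] Let $0<\eps\le\frac1{10}$ and $\theta>0$. For $d\ge d(\eps,\theta)$ there are $w_j\ge0$, with $\sum_jw_j\le\theta$, such that
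\[
\|(\sigma_RA_bG_b\,\mu)_+\|\le\|(\psi_{1-4\eps}\,\mu)_+\|+\sum_{j\ge0}w_jg_j\qquad\text{for all }1-\eps\le R\le1.
\]
\end{enumerate}
In both parts the weights are independent of $R$ and $\mu$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{Prop_pos}, assuming Proposition \ref{Prop_spheres}]
For $h\le d^{-5}$, the density of $\kappa$ is at most $2|B_1|^{-1}\min\{1,(1-|x|)/h\}$. Thus
\begin{equation}\label{mass}
\kappa\{|x|>1-s\}\le2ds\min\{1,s/h\},\qquad\kappa\{|x|<1-s\}\le2e^{-ds}.
\end{equation}
Suppose that $\|(\kappa\mu)_+\|\le\sum_jw_jg_j$ for all $\mu$. Applying this to the dilates of $\mu$ and using Minkowski's inequality in $L^2(\mathrm{d}r/r)$, we get $\nn{(K_h)_+}\le(\sum_jw_j)\nn g$. An additional term $\|(\psi_{1-4\eps}\mu)_+\|$ on the right contributes $(1-4\eps)^{-1}\nn{Y_+}$.

For (i), apply Lemma \ref{Lem_walk} with $j_0=0$. By \eqref{Jensen} and \eqref{mass}, the weights $w_j=2^jp_j(B_1)\le Cd\min\{1,2^{-j}/h\}$ are admissible. Their sum is at most $Cd\log(1/h)$.

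For (ii) and (iii), apply Lemma \ref{Lem_walk} with $2^{-j_0}=b$. The measures $p_j$ contribute weights with sum at most $Cdb/h\le C/d$. The restriction of $p'$ to $\{|y|<1-\eps\}$ has mass at most $2e^{-d(\eps-b)}$, so it contributes the weight $2b^{-1}e^{-d(\eps-b)}=o(1)$. The rest of $p'$ is a mixture, of total mass at most $1$, of measures $\sigma_R$ with $1-\eps\le R\le1$. To these we apply Proposition \ref{Prop_spheres}. We take $\eps=1/10$ for (ii), and $\eps$ small in terms of $\theta$ for (iii).
\end{proof}

\section{Proof of Proposition \ref{Prop_spheres} - Harmonic measure and the heat kernel}\label{Sec4}

Fix $0<\eps\le1/10$. In this section $d$ is large in terms of $\eps$, and the constants $C,c>0$ may depend on $\eps$.

Let $R>0$ and $d^{-8}\le\beta\le d^{-6}$. Let $S=R\,|e_1+\beta U|$, with $U$ uniform in $B_1$, so that $\sigma_RA_{\beta R}=\E\,\sigma_S$. We call $V\in\R^d$ \emph{admissible} if $|V|\le(1-\eps)R$, and then set
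\[
\tau(V)=1-|V|^2/R^2\in[\eps,1].
\]
Let $H_{z,S}\phi$ be the harmonic function in $B_S(z)$ with boundary values $\phi$. For $0\le\phi\in C_c^\infty(\R^d)$ with $\phi\not\equiv0$, define the nonnegative functions
\[
\Theta(y,V)=\E\big[H_{y-V,S}\,\phi(y)\big],\qquad F(y,\tau)=P_{\tau R^2/2d}\,\phi(y).
\]
All statements in this section are invariant under dilations. In their proofs we therefore take $R^2=2d$, so that $F(\cdot,\tau)=P_\tau\phi$.

\subsection{The main comparison}
The point of the next lemma is that a single $L^2$ majorant works for all positions of the center $y-V$.

\begin{lemma}\label{Lem_heat}
There is a function $E\ge0$ with $\|E\|\le C\|\phi\|$ such that, for almost every $y$,
\begin{equation}\label{Fbound}
|\partial_\tau^kF(y,\tau)|\le E(y)\qquad(k=0,1,2,\quad\eps/2\le\tau\le2),
\end{equation}
and, for all admissible $V$,
\begin{equation}\label{expansion}
\Theta(y,V)=F(y,\tau(V))+e(y,V)+e_0(y,V),
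\end{equation}
where $|e|+R\,|\nabla_Ve|\le d^{-1/3}E(y)$ and $|e_0|\le d^{-10}E(y)$.
\end{lemma}

\begin{proof}
We bound suprema in $\tau$ by the fundamental theorem of calculus and Plancherel's theorem. This gives a majorant for \eqref{Fbound}. For \eqref{expansion}, let $\Lambda=(\log d)^3$ and split $\phi=\phi_{\rm lo}+\phi_{\rm hi}$ by a sharp Fourier cutoff at $|\xi|^2=\Lambda$. We write $|\nabla^k\cdot|$ for the Hilbert-Schmidt norm of the tensor of $k$th derivatives. It dominates $|(v\cdot\nabla)^k\cdot|$ for every unit vector $v$, and its $L^2$-norm is computed by the multiplier $|\xi|^k$.

\subsubsection*{Step 1: Low frequencies}
Fix $z$ and $S$, and put $s=S^2/d\in[1,3]$. For $x\in\overline{B_S(z)}$, let
\[
v=\frac{x-z}{\sqrt d},\qquad\tau=\frac{s-|v|^2}2,\qquad w=i\,v\cdot\xi,\qquad\ell=|\xi|^2.
\]
To a real polynomial $Q$ we associate the function
\[
\Phi_Q(x)=(2\pi)^{-d}\int e^{ix\cdot\xi}\,e^{-\tau\ell}\,Q(\tau,w,\ell)\,\widehat{\phi}_{\rm lo}(\xi)\dd\xi.
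\]
We have $\nabla\tau=-v/\sqrt d$, $\Delta\tau=-1$ and $\nabla w=i\xi/\sqrt d$. Differentiation therefore gives $\Delta\Phi_Q=\Phi_{\mathcal LQ}$, where
\[
\mathcal L=-\partial_\tau+d^{-1/2}\mathcal L_1+d^{-1}\mathcal L_2,
\]
and, with $\tilde\partial=\partial_\tau-\ell$,
\[
\mathcal L_1=-2(w\tilde\partial+\ell\partial_w),\qquad\mathcal L_2=(s-2\tau)\tilde\partial^2-2w\tilde\partial\partial_w-\ell\partial_w^2.
\]
Let $Q_{-1}=0$, $Q_0=1$ and $Q_k=\int_0^\tau(\mathcal L_1Q_{k-1}+\mathcal L_2Q_{k-2})\dd\tau$. These polynomials depend polynomially on $s$ and do not otherwise depend on $d$. Take $Q=\sum_{k=0}^{20}d^{-k/2}Q_k$. Then $\Phi_Q=\phi_{\rm lo}$ on $\partial B_S(z)$. Moreover $\mathcal LQ=d^{-21/2}Q'$, where $Q'$ has bounded degree and bounded coefficients.

For a sufficiently large absolute constant $m$, let
\[
E_{\rm lo}=\sum_{a,k\le m}\ \sup_{0\le\tau\le2}|\nabla^a\Delta^kP_\tau\phi_{\rm lo}|,\qquad\text{so that}\quad\|E_{\rm lo}\|\le C\Lambda^{C}\|\phi\|.
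\]
Uniformly in $z$ and $S$, the functions $\Phi_{Q_k}$ and $\Phi_{Q'}$ are bounded by $CE_{\rm lo}$. So are their derivatives with respect to $v$ at fixed $x$. The Green function of $B_S(z)$ is dominated by the Newtonian kernel $\Gamma$, and $\int_{B_{3R}}\Gamma=9R^2/(2(d-2))\le C$. Thus
\[
\big|H_{z,S}\,\phi_{\rm lo}(y)-\Phi_Q(y)\big|\le Cd^{-21/2}\,\big(\Gamma\chi_{B_{3R}}\big)*E_{\rm lo}(y).
\]
The right-hand side has norm at most $d^{-10}\|\phi\|$, and we put this error into $e_0$.

With $z=y-V$, define $e(y,V)=\E\,\Phi_Q(y)-P_{\tau(V)}\phi_{\rm lo}(y)$. At $x=y$ we have $v=V/\sqrt d$ and $\tau=\tau(V)+(S^2-R^2)/2d$. The last term is $O(\beta)$ and is independent of $V$. Hence $|e|+R|\nabla_Ve|\le Cd^{-1/2}E_{\rm lo}$, which is better than required.

\subsubsection*{Step 2: A representation for high frequencies}
The norm of $\sup_{\eps\le\tau\le1}|P_\tau\phi_{\rm hi}|$ is at most $Ce^{-c\Lambda}\|\phi\|$. It remains to prove that
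\begin{equation}\label{high}
\Big\|\sup_V\big|\E\,H_{\cdot-V,S}\,\phi_{\rm hi}(\cdot)\big|\Big\|\le d^{-10}\|\phi\|.
\end{equation}
We linearize the supremum by a measurable admissible choice $V=V(y)$.

Let $q$ be the density of $S^2=R^2(1+2\beta U_1+\beta^2|U|^2)$. Given $|U|$, the ratio $U_1/|U|$ has density proportional to $(1-x^2)^{(d-3)/2}$. Two integrations by parts therefore give $|\widehat q(\omega)|\le d^C(1+\omega^2)^{-1}$. Thus $q$ has an integrable Fourier transform of $L^1$-norm at most $d^C$. The same holds for $s\,q(s)$, which is the product of $q$ and a smooth cutoff.

By the formula for the Poisson kernel, and since
\[
\int_0^\infty P_\tau(\zeta)\,\frac{\mathrm{d}\tau}\tau=\frac2{|\partial B_1|\,|\zeta|^d},
\]
we have
\[
\E\,H_{y-V,S}\,\phi_{\rm hi}(y)=\int_0^\infty\!\!\int_{\R^d}\phi_{\rm hi}(y+\zeta)\,P_\tau(\zeta)\,\big(|\zeta+V|^2-|V|^2\big)\,q\big(|\zeta+V|^2\big)\dd\zeta\,\frac{\mathrm{d}\tau}\tau.
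\]
The integrand vanishes unless $\eps R/2\le|\zeta|\le3R$. Put $\tau_1=\eps^2/16$. By the Chernoff bound for $\chi^2$ variables, the part with $\tau\notin[\tau_1,36]$ is dominated by the convolution of $|\phi_{\rm hi}|$ with a fixed kernel of mass $d^Ce^{-cd}$.

In the remaining part we apply Fourier inversion to $q$ and $s\,q(s)$. This reduces \eqref{high} to the estimate
\begin{equation}\label{chirp}
\|T\phi_{\rm hi}\|\le Ce^{-c(\log d)^2}\|\phi\|,\qquad\text{where}\quad T\varphi(y)=\int\varphi(y+\zeta)\,P_\tau(\zeta)\,e^{i\omega|\zeta+V(y)|^2}\dd\zeta,
\end{equation}
uniformly in $\omega\in\R$ and $\tau\in[\tau_1,36]$.

\subsubsection*{Step 3: The case $|\omega|\ge d^{-1/2}\log d$}
We use the $TT^*$ method. Divide $\R^d$ into at most $C$ sets, on each of which $|V(y)|^2$ varies by at most $d\tau_1$. It suffices to treat one such set. Put $z=y-V(y)$ and $z'=y'-V(y')$. Evaluating a Gaussian integral, we find that the kernel of $TT^*$ has modulus
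\[
P_{2\tau}(y'-y)\,\exp\big(-2\tau\omega^2|z-z'|^2\big).
\]
Fix $y$ and let $y'-y$ have law $P_{2\tau}$. Outside an event of probability $Ce^{-cd}$, we have $|y'-y|^2\ge3d\tau$ and $|2V(y)\cdot(y'-y)|\le d\tau$. If also $y'$ lies in the same set as $y$, then
\[
|y'-z|^2\ge|V(y)|^2+2d\tau\ge|V(y')|^2+d\tau_1.
\]
Hence $|z-z'|\ge|y'-z|-|V(y')|\ge c\sqrt d$. Schur's test gives $\|T\|^2\le C(e^{-c\omega^2d}+e^{-cd})$, which proves \eqref{chirp} in this case.

\subsubsection*{Step 4: The case $|\omega|\le d^{-1/2}\log d$}
Let $\tau'=\tau/(1-4i\omega\tau)$ and $\xi_0=2\omega V(y)$. Then $|\tau'|\le\tau$, $\operatorname{Re}\tau'\ge\tau/2$ and $|\xi_0|\le3\log d$. Up to a factor of modulus at most $1$ that does not depend on $\xi$, the symbol of $T$ is $e^{-\tau'|\xi|^2}e^{-2\tau'\xi_0\cdot\xi}$. Expanding the second exponential, we get
\[
|T\phi_{\rm hi}|\le\sum_{k\ge0}\frac{(6\tau\log d)^k}{k!}\,|\nabla^kP_{\tau'}\phi_{\rm hi}|.
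\]
By Plancherel's theorem,
\[
\|\nabla^kP_{\tau'}\phi_{\rm hi}\|\le e^{-\tau\Lambda/4}(2/\tau)^{k/2}\sqrt{k!}\,\|\phi\|.
\]
Since $\sum_kx^k/\sqrt{k!}\le\sqrt2\,e^{x^2}$, it follows that $\|T\phi_{\rm hi}\|\le Ce^{C(\log d)^2-c\Lambda}\|\phi\|$. This proves \eqref{chirp} and the lemma.
\end{proof}

\subsection{Consequences of positivity}
Put $\eta(\delta)=\delta(\delta+d^{-1/6})$. In the next lemma we omit the variable $y$.

\begin{lemma}\label{Lem_Harnack}
Let $d^{-8}\le\delta\le\eps/8$, and let $V,V'$ be admissible with $|V-V'|\le\delta R$. Then
\begin{align}
|\Theta(V)-\Theta(V')|&\le\big(|\tau(V)-\tau(V')|+3\delta d^{-1/3}\big)E,\label{Lip}\\
\Theta(V)&\le2\,\Theta(V')+8\,\eta(\delta)E.\label{Harn}
\end{align}
\end{lemma}

\begin{proof}
Write $\tau=\tau(V)$ and $\tau'=\tau(V')$, so that $|\tau-\tau'|\le2\delta$. By \eqref{expansion}, the differences $\Theta(V)-\Theta(V')$ and $F(\tau)-F(\tau')$ differ by at most $3\delta d^{-1/3}E$. Together with \eqref{Fbound}, this gives \eqref{Lip}.

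Now let $s=2\delta+d^{-1/6}\le\eps/2$. Since $F(\tau'\pm s)\ge0$, Taylor's formula gives $|F'(\tau')|\le F(\tau')/s+sE/2$. Also $F(\tau')\le\Theta(V')+2d^{-1/3}E$. Therefore
\[
F(\tau)-F(\tau')\le\frac{2\delta}s\big(\Theta(V')+2d^{-1/3}E\big)+\delta sE+2\delta^2E\le\Theta(V')+\big(4\delta^2+5\delta d^{-1/6}\big)E,
\]
and \eqref{Harn} follows.
\end{proof}

We also need a lower bound for $F$ over long time intervals. Its proof combines a Doob transform with Jensen's inequality, in the manner of Donsker and Varadhan \cite{DV}.

\begin{lemma}\label{Lem_Doob}
Let $\eps\le\tau_*\le1$. There is a function $D\ge0$ such that
\[
F(y,\tau)\ge e^{-D(y)}F(y,\tau_*)\quad(\tau_*\le\tau\le1),\qquad\int F(y,\tau_*)^2D(y)\dd y\le C\|\phi\|^2.
\]
\end{lemma}

\begin{proof}
Let $w=P_{\tau_*}\phi>0$. Since $\phi$ has compact support, $\nabla\log w$ is globally Lipschitz. The diffusion $Z_t$ with generator $\mathcal G=\Delta+2\nabla\log w\cdot\nabla$ is thus conservative, and it preserves the measure $w^2\dd y$. Define
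\[
D(y)=\E_y\int_0^1\frac{|\Delta w|}{w}(Z_t)\dd t.
\]
Then $\int w^2D=\int w|\Delta w|\le C\|\phi\|^2$. For $0\le t\le s\le1$, the function $\ell(t,\cdot)=\log(P_{s-t}w/w)$ satisfies
\[
(\partial_t+\mathcal G)\ell=-|\nabla\ell|^2-\Delta w/w,\qquad\ell(s,\cdot)=0.
\]
Its gradient grows at most linearly, so It\^o's formula gives
\[
\ell(0,y)\ge\E_y\int_0^s\frac{\Delta w}{w}(Z_t)\dd t\ge-D(y).\qedhere
\]
\end{proof}

\section{Proof of Proposition \ref{Prop_spheres} - Chaining}\label{Sec5}

Let $1-\eps\le R\le1$ and $m=G_b\mu$. We estimate $\int\phi\cdot\sigma_RA_bm$ for $0\le\phi\in C_c^\infty(\R^d)$ with $\|\phi\|=1$. The supremum of these integrals is $\|(\sigma_RA_bm)_+\|$, provided that this norm is nonzero. We use Section \ref{Sec4} with $\beta=b/R$.

\subsection{The random walk}
Let $\delta\le\eps/24$ be a power of $2$, and let $d$ be large in terms of $\eps$ and $\delta$. Put $\delta_i=2^{1-i}\delta$ and $\eta_i=\eta(\delta_i)$, and define $J$ by $\delta_{J+1}=b$. Then $J\le C\log d$ and $\eta_{i+1}\le\eta_i/2$.

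Let $X_0,\dots,X_J$ be independent random vectors, where $X_i$ has law $G_{\delta_i}$ for $i\ge1$. For part (i) of the proposition we take $X_0=0$. For part (ii), $X_0$ has law $\psi_\rho$ with $\rho=1-4\eps$. The sums $V_i=X_0+\dots+X_i$ satisfy $|V_i|\le\rho+2\delta\le(1-\eps)R$, so they are admissible. Write $\Theta_i=\Theta(y,V_i)$.

We call step $i\ge1$ \emph{typical} if $|X_i\cdot V_{i-1}|\le d^{-1/6}\delta_i$. In part (i), step $0$ is always typical. In part (ii), it is typical if $|X_0|\ge\rho-\delta^2$. Let $\Omega$ be the event that all steps are typical. By concentration on the sphere,
\begin{equation}\label{rare}
\Prob(\Omega^c)\le2Je^{-d^{2/3}/2}+(d+2)e^{-d\delta^2}.
\end{equation}
Put $N=\delta^{-4}$, and let $W=1$ on $\Omega$ and $W=2e^N$ on $\Omega^c$.

The function $V\mapsto\Theta(z+V,V)$ is harmonic, and $W$ is unchanged when all the steps are rotated simultaneously. The mean value property thus gives
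\[
\E\big[W\,\Theta(z+V_J,V_J)\big]=\E[W]\,\sigma_RA_b\phi(z).
\]
Multiplying by $m(z)$, integrating and changing variables, we get
\begin{equation}\label{duality}
\E[W]\int\phi\cdot\sigma_RA_bm=\E\int W\,\Theta_J\;m(y-V_J)\dd y.
\end{equation}

\subsection{An increasing chain of minorants}
We construct functions $0\le L_{-1}\le L_0\le\dots\le L_J\le W\Theta_J$, where $L_i$ depends only on $y$ and $X_0,\dots,X_i$. Let $c_i=72\,\eta_{i+1}E(y)$. For $0\le i\le J$, put
\[
L_i=\begin{cases}(\Theta_i-c_i)_+&\text{if steps $0,\dots,i$ are all typical},\\ L_{i-1}&\text{otherwise}.\end{cases}
\]
The function $L_{-1}$ is chosen in Step 2.

\subsubsection*{Step 1: The steps $i\ge1$}
If step $i$ is typical, then $|\tau(V_i)-\tau(V_{i-1})|\le3\eta_i$. Hence $|\Theta_i-\Theta_{i-1}|\le9\eta_iE$ by \eqref{Lip}. Since $c_{i-1}-c_i\ge36\eta_iE$, we have in all cases
\begin{equation}\label{incr}
0\le L_i-L_{i-1}\le144\,\eta_iE\qquad(1\le i\le J).
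\end{equation}
On $\Omega$, we have $0\le\Theta_J-L_J\le c_J$.

Suppose instead that the first atypical step is $i\ge1$. Then $|V_J-V_{i-1}|\le3\delta_iR$, so \eqref{Harn} gives $\Theta_{i-1}\le2\Theta_J+c_{i-1}$. Therefore $L_J=L_{i-1}\le2\Theta_J\le W\Theta_J$.

\subsubsection*{Step 2: The initial step}
In part (i) we take $L_{-1}=0$. Then $0\le L_0-L_{-1}\le3E$.

In part (ii), let
\[
\tau_0=1-\rho^2/R^2,\qquad\tau_*=1-(\rho+2\delta)^2/R^2.
\]
Then $\eps\le\tau_*\le\tau(V_J)$ and $0\le\tau_0-\tau_*\le5\delta$. Let $D$ be given by Lemma \ref{Lem_Doob}, assume that $e^Nd^{-1/3}\le\delta^2$, and put
\[
L_{-1}=\big(F(\cdot,\tau_0)-150\,\delta^2E\big)_+\,\chi_{\{D\le N\}}.
\]
Note that $\|L_{-1}\|\le\|\phi\|=1$. Since $F(\cdot,2\tau_*-\tau_0)\ge0$, inequality \eqref{Fbound} gives
\begin{equation}\label{second}
F(\cdot,\tau_0)\le2F(\cdot,\tau_*)+25\delta^2E.
\end{equation}
On $\{D\le N\}$, Lemma \ref{Lem_Doob} and \eqref{expansion} give $F(\cdot,\tau_*)\le e^N(\Theta_J+2d^{-1/3}E)$. Hence $L_{-1}\le2e^N\Theta_J$ everywhere. This shows that $L_J\le W\Theta_J$ when step $0$ is atypical.

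When step $0$ is typical, we have $|\tau(V_0)-\tau_0|\le3\delta^2$, and so $|\Theta_0-F(\cdot,\tau_0)|\le5\delta^2E$. Also $c_0\le144\delta^2E$. Using \eqref{second}, we find that in all cases
\begin{equation}\label{top}
0\le L_0-L_{-1}\le180\,\delta^2E+2F(\cdot,\tau_*)\,\chi_{\{D>N\}}.
\end{equation}
By Lemma \ref{Lem_Doob} and Chebyshev's inequality, the right-hand side has norm at most $C_\eps(\delta^2+N^{-1/2})=2C_\eps\delta^2$.

Finally, in both parts,
\begin{equation}\label{bottom}
0\le W\Theta_J-L_J\le\big(72\,\eta(b)+6e^N\chi_{\Omega^c}\big)E.
\end{equation}

\subsection{Conclusion}
In \eqref{duality}, write
\[
W\Theta_J=L_{-1}+\sum_{i=0}^J(L_i-L_{i-1})+(W\Theta_J-L_J).
\]
Every term is nonnegative. In the term with index $i$, we first average over $X_{i+1},\dots,X_J$. This replaces $m(y-V_J)$ by
\[
\big(G_{\delta_{i+1}}\cdots G_{\delta_{J+1}}\mu\big)(y-V_i).
\]
By \eqref{Jensen}, the positive part of this function has norm at most $\|(G_{\delta_{i+1}}\mu)_+\|=\tilde g_{i+1}/\delta_{i+1}$, where $\tilde g_i$ denotes the number $g_j$ with $2^{-j}=\delta_i$.

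We now apply the Cauchy-Schwarz inequality in $y$. By \eqref{incr}, the term with index $i\ge1$ contributes at most
\[
C_\eps\,\frac{\eta_i}{\delta_{i+1}}\,\tilde g_{i+1}=2C_\eps\big(\delta_i+d^{-1/6}\big)\,\tilde g_{i+1}.
\]
By \eqref{rare} and \eqref{bottom}, the last term contributes at most $C_\eps d^{-1/6}\tilde g_{J+1}$ once $d$ is large. These weights are independent of $R$ and $\mu$, and their sum is at most $C_\eps(\delta+d^{-1/6}\log d)$. Recall also that $\E[W]\ge1$.

For part (i), take $\eps=1/10$ and $\delta=2^{-8}$. Here $L_{-1}=0$, and the term with index $0$ contributes at most $C\tilde g_1$. This proves (i).

For part (ii), the term with index $0$ contributes at most $C_\eps\delta\,\tilde g_1$, by \eqref{top}. In the term with $L_{-1}$ we average over all the steps and use \eqref{Jensen}:
\[
\int L_{-1}\cdot\big(\psi_\rho G_{\delta_1}\cdots G_{\delta_{J+1}}\mu\big)\le\|(\psi_\rho\mu)_+\|.
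\]
Choose $\delta$ small in terms of $\eps$ and $\theta$, and then $d$ large. This proves (ii), and with it Proposition \ref{Prop_pos} and Theorem \ref{Thm1}. \qed

\begin{thebibliography}{99}

\bibitem{ACP} J. M. Aldaz, L. Colzani and J. P\'erez L\'azaro, Optimal bounds on the modulus of continuity of the uncentered Hardy-Littlewood maximal function, J. Geom. Anal. 22 (2012), 132--167.

\bibitem{AP} J. M. Aldaz and J. P\'erez L\'azaro, Functions of bounded variation, the derivative of the one dimensional maximal function, and applications to inequalities, Trans. Amer. Math. Soc. 359 (2007), 2443--2461.

\bibitem{BW} C. Bilz and J. Weigt, The one-dimensional centred maximal function diminishes the variation of indicator functions, arXiv:2107.12404.

\bibitem{CS} E. Carneiro and B. F. Svaiter, On the variation of maximal operators of convolution type, J. Funct. Anal. 265 (2013), 837--865.

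\bibitem{DV} M. D. Donsker and S. R. S. Varadhan, On a variational formula for the principal eigenvalue for operators with maximum principle, Proc. Nat. Acad. Sci. U.S.A. 72 (1975), 780--783.

\bibitem{Ki} J. Kinnunen, The Hardy-Littlewood maximal function of a Sobolev function, Israel J. Math. 100 (1997), 117--124.

\bibitem{Ku} O. Kurka, On the variation of the Hardy-Littlewood maximal function, Ann. Acad. Sci. Fenn. Math. 40 (2015), 109--133.

\bibitem{LMP} S.-Y. Liao, J. Madrid and E. A. Palsson, Sharp derivative inequalities for maximal functions, arXiv:2610.39178.

\bibitem{LMPW} S.-Y. Liao, J. Madrid, E. Palsson and J. Weigt, Sharp higher order regularity of discrete maximal functions, arXiv:2607.10753.

\bibitem{Lo} Z. Long, Endpoint gradient bounds for centered convex maximal operators and probability kernels, arXiv:2610.35760.

\bibitem{Ma} J. Madrid, The norm of the centered Hardy-Littlewood maximal operator, arXiv:2609.12440.

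\bibitem{Mu} M. E. Muller, Some continuous Monte Carlo methods for the Dirichlet problem, Ann. Math. Statist. 27 (1956), 569--589.

\bibitem{OA} OpenAI, An endpoint gradient bound for the centered disk maximal operator, preprint (2026), github.com/openai/math.

\bibitem{St} E. M. Stein, The development of square functions in the work of A. Zygmund, Bull. Amer. Math. Soc. (N.S.) 7 (1982), 359--376.

\bibitem{SS} E. M. Stein and J.-O. Str\"omberg, Behavior of maximal functions in $\R^n$ for large $n$, Ark. Mat. 21 (1983), 259--269.

\end{thebibliography}

\end{document}
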